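\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\def\bC{\mathbb{C}}
\def\bP{\mathbb{P}}
\def\bR{\mathbb{R}}
\def\cC{\mathcal{C}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\fb{\mathfrak{b}}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}{Question}

\begin{document}

\title{Independence of ramification conditions on real linear series}
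\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study linear series on the projective line with ramification imposed at real points, that is, intersections of osculating Schubert varieties. By a theorem of Mukhin--Tarasov--Varchenko, such an intersection is transverse when it is finite. We determine what remains true in positive dimension: any number of these Schubert cells meet transversely at every \textit{real} point, but they can fail to do so at a non-real point. It follows that the singularities of the intersection at its real points are products of Schubert singularities, and that the topology of its real locus depends only on the cyclic order of the marked points. This was known in dimensions 0 and 1. We also obtain a Gieseker--Petri theorem for real linear series with ramification at any number of points, on an open set of real curves of each genus. The main step is an application of Green's formula on the upper half-plane.
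\end{abstract}

\maketitle

\section{Introduction}\label{intro}

\begin{question}\label{main_question}
Let $p_1,\ldots,p_n$ be distinct real points of $\bP^1$. Let $V$ be a linear series of rank $r$ and degree $d$ on $\bP^1$, with vanishing sequence $a^i$ at $p_i$. Does preserving the vanishing sequences $a^1,\ldots,a^n$ impose independent conditions on the first-order deformations of $V$?
\end{question}

This is a question about the Grassmannian $G=\Gr(r+1,H^0(\bP^1,\cO(d)))$. The series with vanishing sequence $a=(a_0<\cdots<a_r)$ at $p$ form a Schubert cell $\Omega^\circ_a(p)\subset G$ of codimension $|a|=\sum_j(a_j-j)$, and we ask whether the cells $\Omega^\circ_{a^i}(p_i)$ meet transversely at $V$. The flags in question osculate a rational normal curve, so they are not general once $n\ge3$, and Kleiman's theorem does not apply. Nevertheless, writing $\Omega_a(p)$ for the closure of $\Omega_a^\circ(p)$, Eisenbud--Harris \cite[Theorem 2.3]{eh_cusp} showed that every component of an intersection
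\begin{equation}\label{intersection}
X=\Omega_{b^1}(p_1)\cap\cdots\cap\Omega_{b^n}(p_n)
\end{equation}
has the expected dimension
\begin{equation*}
\rho=(r+1)(d-r)-\sum_{i=1}^n|b^i|.
\end{equation*}
This is the basic input to the theory of limit linear series \cite{eh_lls}.

When $\rho=0$, the Shapiro--Shapiro conjecture asserts that (\ref{intersection}) is transverse and consists of real points. Reality was proved by Eremenko--Gabrielov \cite{eg} for $r=1$, and the full statement by Mukhin--Tarasov--Varchenko \cite{mtv1,mtv2}; see \cite{lp,kp} for later approaches, and \cite{speyer} for the resulting covering spaces of $\overline{\cM}_{0,n}(\bR)$. When $\rho=1$, Levinson \cite{levinson} proved that $X$ is smooth at its real points, and that the topology of $X(\bR)$ does not change as the $p_i$ move without colliding. He left open whether $X$ is smooth elsewhere. These \textit{Schubert curves} are studied further in \cite{gl}. When $n\le2$, we have a Richardson variety, and transversality is classical.

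The argument for $\rho=1$ is a reduction to $\rho=0$: a real series in $X$ has one ramification point which has not been prescribed, and that point is necessarily real. For $\rho\ge2$, the extra ramification points may come in conjugate pairs, and the reduction is no longer available. To our knowledge, Question \ref{main_question} has remained open in this range, even for real $V$. Our main result answers it for real $V$, with no restriction on the numerical data.

\begin{thm}\label{real_transversality}
Let $p_1,\ldots,p_n\in\bP^1(\bR)$ be distinct, and let $V\in G(\bR)$ have vanishing sequence $a^i$ at $p_i$. Then the cells $\Omega^\circ_{a^i}(p_i)$ meet transversely at $V$. That is, the map
\begin{equation}\label{normal_map}
T_VG\to\bigoplus_{i=1}^nT_VG/T_V\Omega^\circ_{a^i}(p_i)
\end{equation}
is surjective.
\end{thm}

Nothing is assumed about the ramification of $V$ away from the $p_i$. For the proof, we encode a linear relation among the conormal spaces of the cells as a rational function $\Phi(s,t)$ of two variables. We then show that $|\Phi(t,\bar t)|^2$ is the Laplacian of a function on the upper half-plane having no flux through the boundary, which forces $\Phi=0$. The argument does not use the case $\rho=0$.

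Theorem \ref{real_transversality} gives both the local structure of $X$ along its real locus and the behavior of this locus in families.

\begin{thm}\label{structure}
Let $p_1,\ldots,p_n\in\bP^1(\bR)$ be distinct, and let $X$ be the scheme (\ref{intersection}).
\begin{enumerate}
\item[(a)] The analytic germ of $X$ at a real point $V$ is the product of a smooth germ and of the transverse singularities of the $n$ Schubert varieties $\Omega_{b^i}(p_i)$ at $V$. In particular, $X$ is normal at $V$, and is smooth at $V$ if and only if every $\Omega_{b^i}(p_i)$ is. If $\rho\le2$, then $X$ is smooth at all of its real points.
\item[(b)] Let $p'_1,\ldots,p'_n\in\bP^1(\bR)$ be distinct points in the same cyclic order as the $p_i$. Then there is a homeomorphism of $G(\bR)$, isotopic to the identity, which carries $\Omega^\circ_a(p_i)(\bR)$ onto $\Omega^\circ_a(p'_i)(\bR)$ for all $a$ and $i$. In particular, the topology of $X(\bR)$ depends on the $p_i$ only through their cyclic order.
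\end{enumerate}
\end{thm}

For two flags, part (a) is the description of the singularities of Richardson varieties given by Knutson--Woo--Yong \cite{kwy}.

When $\rho=0$, every point of $X$ is real, so one might expect the hypothesis on $V$ in Theorem \ref{real_transversality} to be superfluous. It is not: for non-real $V$, the answer to Question \ref{main_question} can be negative. In the following statement, the unit circle plays the role of the real line, to which it is carried by an automorphism of $\bP^1$.

\begin{thm}\label{counterexample}
Let $r=2$ and $d=27$, and let $p_1,\ldots,p_{14}$ be the $14$-th roots of unity. Then the series
\begin{equation*}
V=\langle 1+6t^{14},\ 2t^2+5t^{16},\ 15t^{13}-t^{27}\rangle
\end{equation*}
has vanishing sequence $(0,2,4)$ at each $p_i$, and the cells $\Omega^\circ_{(0,2,4)}(p_i)$ do not meet transversely at $V$. Thus their intersection, which has dimension $33$, is singular at $V$.
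\end{thm}

Lastly, we turn to positive genus. For a smooth pointed curve $(C,p_1,\ldots,p_n)$ of genus $g$, let $G^r_d(C,p_\bullet,a^\bullet)$ be the scheme of linear series with vanishing sequence at least $a^i$ at $p_i$. Its expected dimension is
\begin{equation}\label{rho_g}
\rho=g-(r+1)(g-d+r)-\sum_{i=1}^n|a^i|.
\end{equation}
If the pointed curve is general and $n\le2$, then this scheme is smooth wherever the vanishing sequences are exactly the $a^i$. This is due to Gieseker \cite{gieseker} for $n=0$, and to Chan--Osserman--Pflueger \cite{cop} for $n\le2$. Using the cuspidal degeneration of \cite{eh_cusp}, we prove the analogous statement for real series and any $n$.

\begin{thm}\label{petri}
Fix $g\ge0$, $n\ge1$ and $d$. Let $C_0$ be the pointed curve obtained from $\bP^1$ by pinching $g$ real points to ordinary cusps and marking $n$ other real points. In any real algebraic family of pointed curves containing $C_0$, every smooth real fiber $(C,p_1,\ldots,p_n)$ close enough to $C_0$ has the following property. If $(L,V)$ is a real linear series on $C$ of degree $d$ and any rank $r$, with vanishing sequence $a^i$ at $p_i$, then $G^r_d(C,p_\bullet,a^\bullet)$ is smooth of dimension $\rho$ at $(L,V)$.

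In particular, when $2g-2+n>0$, this property holds on a non-empty Euclidean open subset of $\cM_{g,n}(\bR)$.
\end{thm}

Two questions about non-real series are not settled here. The points in Theorem \ref{counterexample} are special, so we do not decide whether the theorem of \cite{cop} holds for all complex series on a general curve with $n\ge3$ marked points. The dimension in that example is large, so we also do not decide whether Schubert \textit{curves} are smooth.

In \S \ref{preliminary_section}, we fix notation and describe the conormal space of a Schubert cell. The heart of the paper is \S \ref{real_section}, which contains the proof of Theorem \ref{real_transversality}. Theorems \ref{structure} and \ref{counterexample} are proved in \S \ref{singularities_section}, and Theorem \ref{petri} in \S \ref{cuspidal_section}.

\section{Preliminaries}\label{preliminary_section}

\subsection{Conventions}
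The ground field is $\bC$ unless we say otherwise, and an object is \textbf{real} if it is defined over $\bR$. A linear series of rank $r$ on a smooth projective curve $C$ is a line bundle $L$ with a subspace $V\subset H^0(C,L)$ of dimension $r+1$. Its \textbf{vanishing sequence} at $p$ is the increasing list of the orders of vanishing at $p$ of the non-zero elements of $V$. The indices $\alpha,\beta$ always run from $0$ to $r$. On $\bP^1$, we fix a real coordinate $t$, and identify $W=H^0(\bP^1,\cO(d))$ with the polynomials of degree at most $d$.

The \textbf{order} of a Laurent series $\Phi\in\bC[[x,y]][x^{-1},y^{-1}]$, written $\ord\Phi$, is the smallest total degree $j+k$ of a monomial $x^jy^k$ occurring in it, with $\ord 0=\infty$. The order of a product is at least the sum of the orders. If $\Phi$ is a finite sum of products $v(s)\eta(t)$ of rational functions, then $\ord_p\Phi$ is the order of its expansion in $x=s-p$ and $y=t-p$. The same definition applies when $v,\eta$ are rational sections of two line bundles on a smooth curve. It is independent of the local coordinate and of the trivializations, because changing these multiplies each monomial by a unit of $\bC[[x,y]]$.

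\subsection{Schubert cells}\label{cells}
Let $J=\bC[x]/(x^{d+1})$. Let $B\subset\GL(J)$ be the subgroup preserving all of the ideals $(x^j)$, and let $\fb$ be its Lie algebra. The Schubert cells in $\Gr(r+1,J)$ are the orbits of $B$. Thus, if $V\subset J$ has vanishing sequence $a$, then the normal space at $V$ to the cell containing $V$ is
\begin{equation}\label{normal_space}
N=\Hom(V,J)\big/\bigl(\End(V)+\fb|_V\bigr),
\end{equation}
and has dimension $|a|$. Taylor expansion at $p$ identifies $W$ with $J$, and these cells with the $\Omega^\circ_a(p)$.

We identify $J^\vee$ with the span of $y^{-1},\ldots,y^{-d-1}$, by the pairing $(v,\eta)\mapsto\Res_{0}v(y)\eta(y)\,dy$. Given a basis $v_0,\ldots,v_r$ of $V$, an element of $\Hom(V,J)^\vee=V\otimes J^\vee$ is then a Laurent polynomial
\begin{equation*}
\Phi(x,y)=\sum_\alpha v_\alpha(x)\eta_\alpha(y),
\end{equation*}
whose value on $\varphi\in\Hom(V,J)$ is $\sum_\alpha\Res_0\varphi(v_\alpha)\eta_\alpha\,dy$.

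\begin{lem}\label{conormal}
We have $\Phi\in N^\vee$ if and only if $\Res_0v_\beta\eta_\alpha\,dy=0$ for all $\alpha,\beta$, and $\ord\Phi\ge0$.
\end{lem}

\begin{proof}
The first condition says that $\Phi$ vanishes on $\End(V)$. For the second, write $\Phi=\sum_{j,k}c_{jk}x^jy^{-k-1}$. The space $\fb$ is spanned by the maps sending $x^j$ to $x^k$ and all other monomials to zero, where $k\ge j$. The value of $\Phi$ on such a map is $c_{jk}$. Hence $\Phi$ vanishes on $\fb|_V$ if and only if $c_{jk}=0$ whenever $j-k-1<0$.
\end{proof}

We will use two facts about Schubert varieties in a Grassmannian: they are normal \cite{rr}, and the singular locus of each is a union of cells of codimension at least $3$ in it \cite{lw}.

\section{Real series in genus 0: Proof of Theorem \ref{real_transversality}}\label{real_section}

After a real change of coordinate, we may assume throughout this section that none of the $p_i$ is $\infty$.

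\subsection{Admissible kernels}

\begin{defn}\label{admissible}
Let $p_1,\ldots,p_n\in\bR$ be distinct, and let $v_\alpha,\eta_\alpha\in\bR(t)$. We say that the expression
\begin{equation*}
\Phi(s,t)=\sum_\alpha v_\alpha(s)\eta_\alpha(t)
\end{equation*}
is an \textbf{admissible kernel} if the following conditions hold.
\begin{enumerate}
\item[(A1)] For all $\alpha,\beta$, the differential $v_\beta\eta_\alpha\,dt$ is regular on $\bP^1\setminus\{p_1,\ldots,p_n\}$, and has residue zero at each $p_i$.
\item[(A2)] For all $i$, we have $\ord_{p_i}\bigl(\Phi(s,t)\Phi(t,s)\bigr)\ge0$.
\end{enumerate}
\end{defn}

\subsection{Outline of Proof}
We show in Lemma \ref{relation_gives_kernel} that a failure of transversality at a real point produces a non-zero admissible kernel, and in Proposition \ref{vanishing} that no such kernel exists. In the second step, (A1) allows us to integrate the matrix $(v_\beta\eta_\alpha)$ to a matrix $F$ of real rational functions. The function $h=\tr\bigl((\im F)^2\bigr)$ then vanishes to second order along the real axis. Although the form $A\mapsto\tr(A^2)$ is indefinite, $h$ is subharmonic, because $F'$ has rank at most one. The entries of $F$ may have poles of high order at the $p_i$, but (A2) says that these cancel in $h$.

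\subsection{From conormal vectors to kernels}

\begin{lem}\label{relation_gives_kernel}
Suppose that $V$ is real, and that (\ref{normal_map}) is not surjective. Then there exists a non-zero admissible kernel.
\end{lem}

\begin{proof}
The map (\ref{normal_map}) is defined over $\bR$. Hence there are real conormal vectors $\Phi_i$ to the cells $\Omega^\circ_{a^i}(p_i)$ at $V$, not all zero, whose sum in $V\otimes W^\vee$ is zero. Choose a real basis $v_0,\ldots,v_r$ of $V$. As in \S \ref{cells}, write
\begin{equation*}
\Phi_i(s,t)=\sum_\alpha v_\alpha(s)\eta_{\alpha,i}(t),
\end{equation*}
where $\eta_{\alpha,i}$ is a real polynomial in $(t-p_i)^{-1}$ without constant term. Put $\eta_\alpha=\sum_i\eta_{\alpha,i}$ and $\Phi(s,t)=\sum_\alpha v_\alpha(s)\eta_\alpha(t)$. The principal part of $\eta_\alpha$ at $p_i$ is $\eta_{\alpha,i}$, so the $\eta_\alpha$ are not all zero, and $\Phi\neq0$.

The relation among the $\Phi_i$ says that
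\begin{equation*}
\sum_{i=1}^n\Res_{p_i}t^j\eta_\alpha\,dt=0\qquad(0\le j\le d).
\end{equation*}
The left hand side is the coefficient of $t^{-j-1}$ in the expansion of $\eta_\alpha$ at infinity, and $\eta_\alpha(\infty)=0$. Therefore $\eta_\alpha=O(t^{-d-2})$, and $v_\beta\eta_\alpha\,dt$ is regular at infinity. Its residue at $p_i$ is that of $v_\beta\eta_{\alpha,i}\,dt$, which is zero by Lemma \ref{conormal}. This gives (A1).

By Lemma \ref{conormal} again, $\ord_{p_i}\Phi_i\ge0$. For $j\neq i$, the function $\Phi_j$ is regular at $(p_i,p_i)$. Thus $\ord_{p_i}\Phi\ge0$, which implies (A2).
\end{proof}

\subsection{Vanishing of admissible kernels}

\begin{prop}\label{vanishing}
Every admissible kernel is zero.
\end{prop}

\begin{proof}
Let $M(t)$ be the square matrix with entries $M_{\alpha\beta}=\eta_\alpha v_\beta$. We have
\begin{equation}\label{trace_identity}
\tr\bigl(M(s)M(t)\bigr)=\sum_{\alpha,\beta}\eta_\alpha(s)v_\beta(s)\eta_\beta(t)v_\alpha(t)=\Phi(s,t)\Phi(t,s).
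\end{equation}
By (A1), there is a matrix $F(t)$ of real rational functions, with poles only at the $p_i$, such that $F'=M$ and $F(\infty)=0$. On $\bC\setminus\{p_1,\ldots,p_n\}$, define
\begin{equation*}
Y=\im F,\qquad h=\tr(Y^2).
\end{equation*}
Here and below, real parts, imaginary parts and complex conjugates of matrices are taken entry by entry.

\vskip 3pt
\noindent\textit{The Laplacian.} The entries of $Y$ are harmonic, and the derivatives of $Y$ with respect to $\re t$ and $\im t$ are $\im M$ and $\re M$, respectively. Therefore
\begin{equation*}
\Delta h=2\tr\bigl((\im M)^2+(\re M)^2\bigr)=2\tr\bigl(M\overline{M}\bigr).
\end{equation*}
Because the $v_\alpha$ and $\eta_\alpha$ are real, we have $\overline{M(t)}=M(\bar t)$ and $\overline{\Phi(t,\bar t)}=\Phi(\bar t,t)$. Away from the finitely many poles of the $v_\alpha$ and $\eta_\alpha$, formula (\ref{trace_identity}) now gives
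\begin{equation}\label{laplacian}
\Delta h(t)=2\,|\Phi(t,\bar t)|^2.
\end{equation}

\vskip 3pt
\noindent\textit{The boundary terms.} For small $\epsilon>0$, consider the region
\begin{equation*}
U_\epsilon=\{t\in\bC:\ \im t>0,\ |t|<1/\epsilon,\ |t-p_i|>\epsilon\text{ for all }i\}.
\end{equation*}
By Green's formula, the integral of $\Delta h$ over $U_\epsilon$ is the flux of $\nabla h$ through $\partial U_\epsilon$. The boundary has three kinds of pieces.

On the segments of the real axis, $F$ is real. Hence $Y=0$ and $\nabla h=0$ there.

On the large semicircle, $F=O(\epsilon)$ and $F'=O(\epsilon^2)$. Hence $\nabla h=O(\epsilon^3)$, and the flux is $O(\epsilon^2)$.

On the small semicircle about $p_i$, expand $F=\sum_jF_j(t-p_i)^j$, where the $F_j$ are real matrices and $j$ is bounded below. The coefficient of $(s-p_i)^{j-1}(t-p_i)^{k-1}$ in (\ref{trace_identity}) is $jk\tr(F_jF_k)$. Condition (A2) therefore says that
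\begin{equation}\label{cancellation}
\tr(F_jF_k)=0\quad\text{whenever }jk\neq0\text{ and }j+k<2.
\end{equation}
In polar coordinates $t=p_i+\sigma e^{\sqrt{-1}\theta}$, we have $Y=\sum_{j\neq0}F_j\sigma^j\sin j\theta$, the series converging absolutely for small $\sigma>0$. By (\ref{cancellation}),
\begin{equation*}
h=\sum_{\substack{jk\neq0\\ j+k\ge2}}\tr(F_jF_k)\,\sigma^{j+k}\sin j\theta\,\sin k\theta.
\end{equation*}
Thus $\partial h/\partial\sigma=O(\sigma)$, uniformly in $\theta$, and the flux through this semicircle is again $O(\epsilon^2)$.

\vskip 3pt
\noindent\textit{Conclusion.} Combining these estimates with (\ref{laplacian}), the integral of $|\Phi(t,\bar t)|^2$ over $U_\epsilon$ tends to zero with $\epsilon$. The integrand is non-negative, and the regions $U_\epsilon$ increase to the upper half-plane. Hence $\Phi(t,\bar t)=0$ wherever it is defined in the upper half-plane. These pairs $(t,\bar t)$ are Zariski dense in $\bC^2$, so the rational function $\Phi$ is zero.
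\end{proof}

\begin{proof}[Proof of Theorem \ref{real_transversality}]
If (\ref{normal_map}) were not surjective, Lemma \ref{relation_gives_kernel} would contradict Proposition \ref{vanishing}.
\end{proof}

\subsection{Variants}
Suppose that $d=2r+1$. Then $W$ carries an $\SL_2$-invariant real symplectic form, for which the osculating flags are isotropic. Theorem \ref{real_transversality} also holds for the osculating Schubert cells of the Lagrangian Grassmannian. Indeed, the trace form identifies a conormal vector at $V$ to such a cell with an element of $\mathfrak{sp}(W)$ which kills $V$, has image in $V$, and strictly increases the order of vanishing at $p_i$. By Lemma \ref{conormal}, an endomorphism of $W$ with these three properties is also conormal to the cell of $G$ through $V$. So a relation among conormal vectors in the Lagrangian Grassmannian is also one in $G$.

\section{Singularities and isotopy: Proof of Theorems \ref{structure} and \ref{counterexample}}\label{singularities_section}

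\subsection{Local structure at a real point}

\begin{proof}[Proof of Theorem \ref{structure}(a)]
Let $a^i$ be the vanishing sequence of $V$ at $p_i$, and let $B_i\subset\GL(W)$ be the stabilizer of the osculating flag at $p_i$. Choose a smooth analytic germ $S_i\subset G$ at $V$, of dimension $|a^i|$, which is transverse to the orbit $B_iV=\Omega^\circ_{a^i}(p_i)$. By the \textbf{transverse singularity} of $\Omega_{b^i}(p_i)$ at $V$, we mean the germ $Z_i=S_i\cap\Omega_{b^i}(p_i)$.

Choose a subspace $\mathfrak{c}_i$ of the Lie algebra of $B_i$ which maps isomorphically onto the tangent space of the orbit. Then $(\gamma,V')\mapsto\exp(\gamma)V'$ is an isomorphism of germs $\mathfrak{c}_i\times S_i\to G$. Let $\pi_i:(G,V)\to(S_i,V)$ be the resulting projection. As $\Omega_{b^i}(p_i)$ is stable under $B_i$, its germ at $V$ is $\pi_i^{-1}(Z_i)\cong\mathfrak{c}_i\times Z_i$. In particular, $Z_i$ is normal, and is smooth if and only if $\Omega_{b^i}(p_i)$ is smooth at $V$.

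The kernel of $d\pi_i$ at $V$ is $T_V\Omega^\circ_{a^i}(p_i)$, so Theorem \ref{real_transversality} says that
\begin{equation*}
(\pi_1,\ldots,\pi_n):(G,V)\to S_1\times\cdots\times S_n
\end{equation*}
is a submersion. The germ of $X$ is the preimage of $Z_1\times\cdots\times Z_n$, and is therefore the product of this space with a smooth germ. The statements on normality and smoothness follow.

Finally, if $X$ is singular at $V$, then so is some $\Omega_{b^i}(p_i)$, and so $|a^i|\ge|b^i|+3$ by \S \ref{cells}. For the other indices we have $|a^j|\ge|b^j|$, while $\sum_j|a^j|\le\dim G$ by the surjectivity of (\ref{normal_map}). Hence $\rho\ge3$.
\end{proof}

\subsection{Moving the marked points}
We use the following facts from \cite[Chapters I and II]{gwpl}. Products of Whitney stratifications, and their pullbacks under smooth maps transverse to all strata, are Whitney stratifications. By Thom's first isotopy lemma, a proper smooth map which is a submersion on each stratum of a Whitney stratification is locally topologically trivial, by homeomorphisms preserving the strata.

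\begin{proof}[Proof of Theorem \ref{structure}(b)]
The real cells $\Omega^\circ_a(0)(\bR)$ form a Whitney stratification of $G(\bR)$. Indeed, they are semi-algebraic, so the Whitney conditions hold at a general point of each cell, and they are the orbits of a group, so the conditions hold everywhere. Give $G(\bR)^n$ the product stratification.

As the two configurations have the same cyclic order, they are joined by a smooth path $(p_1(\tau),\ldots,p_n(\tau))$ of configurations of distinct real points, defined on an open interval $I\supset[0,1]$. The group $\SL_2(\bR)$ acts on $\bP^1$ and on $G$, with $\gamma\,\Omega^\circ_a(p)=\Omega^\circ_a(\gamma p)$. Choose smooth paths $\gamma_i:I\to\SL_2(\bR)$ such that $\gamma_i(\tau)p_i(\tau)=0$, and define
\begin{equation*}
\Psi:G(\bR)\times I\to G(\bR)^n,\qquad\Psi(V,\tau)=(\gamma_1(\tau)V,\ldots,\gamma_n(\tau)V).
\end{equation*}
By Theorem \ref{real_transversality}, the map $\Psi(\cdot,\tau)$ is transverse to every stratum, for each fixed $\tau$. It follows that the preimages of the strata form a Whitney stratification of $G(\bR)\times I$, and that the projection to $I$ is a submersion on each of them. This projection is proper, so it has a trivialization over $[0,1]$ preserving the strata. The fibers of the strata over $\tau$ are the sets $\bigcap_i\Omega^\circ_{a^i}(p_i(\tau))(\bR)$, so the trivialization is the required isotopy.
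\end{proof}

\begin{rem}
The known results of \cite{mtv1,mtv2} can be recovered as follows. Take $\rho=0$ and $|b^i|=1$ for all $i$. Sottile \cite{sottile} found real points $p_i$ for which $X$ consists of $\deg G$ real points. By Theorem \ref{structure}(b) and relabeling, the same holds for all distinct real $p_i$. The map sending a series to its ramification divisor is finite and flat, hence open, so every series with only real ramification is a limit of these, and is real. Transversality is then a case of Theorem \ref{real_transversality}.
\end{rem}

\subsection{A singular non-real point}
We use cyclic symmetry to reduce Theorem \ref{counterexample} to a calculation in three dimensions. Linear series with cyclic symmetry were studied by Purbhoo \cite{purbhoo}, and the collision of two invariant solutions found below is similar to the one used by Mukhin--Varchenko \cite{mv} in the Gaudin model.

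For $k\in\{0,2,13\}$ and a parameter $c$, put
\begin{equation*}
w_k=\frac{(k+14-c)\,t^k+(c-k)\,t^{k+14}}{14},
\end{equation*}
and let $V_c=\langle w_0,w_2,w_{13}\rangle$. The series of Theorem \ref{counterexample} is $V=V_{12}$.

\begin{lem}\label{tangent_family}
The series $V$ has vanishing sequence $(0,2,4)$ at $t=1$. The tangent vector of the family $V_c$ at $c=12$ is non-zero, and is tangent to the cell $\Omega^\circ_{(0,2,4)}(1)$.
\end{lem}

\begin{proof}
Use the local coordinate $x=\log t$, and multiply all sections by the unit $t^{-c}$. Neither operation affects orders of vanishing. Setting $m=c-k-7$, the section $w_k$ becomes
\begin{equation*}
f(x)=\frac{(7-m)e^{-(7+m)x}+(7+m)e^{(7-m)x}}{14}.
\end{equation*}
Differentiating, we find $f(0)=1$, $f'(0)=0$, and
\begin{equation*}
f''(0)=49-m^2,\qquad f'''(0)=2(m^3-49m),\qquad f^{(4)}(0)=(49-m^2)(49+3m^2).
\end{equation*}

Now work over $\bC[\epsilon]/(\epsilon^2)$, with $c=12+\epsilon$. Then $m=m_0+\epsilon$, where $m_0=5,3,-8$ for $k=0,2,13$, respectively. These three numbers are the roots of $m_0^3-49m_0+120$. Hence
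\begin{equation*}
f'''(0)=-240+\epsilon(6m_0^2-98)=-240+196\epsilon-6\epsilon(49-m^2).
\end{equation*}
Consequently, every element $f$ of $t^{-c}V_{c}$ satisfies
\begin{equation}\label{two_relations}
f'(0)=0,\qquad f'''(0)=(-240+196\epsilon)f(0)-6\epsilon f''(0).
\end{equation}

On our three generators, the values $f(0),f''(0),f^{(4)}(0)$ are polynomials of degrees $0,1,2$ in $m^2$, and the numbers $m_0^2=25,9,64$ are distinct. So there is a basis $f_0,f_2,f_4$ of $t^{-c}V_c$ dual to these three functionals. By (\ref{two_relations}), each $f_j$ is $x^j$ times a unit. Setting $\epsilon=0$ gives the vanishing sequence of $V$. Moreover, we have extended a basis of $V$ realizing this sequence to first order without lowering any order of vanishing, so the tangent vector is tangent to the cell.

Finally, $\partial w_0/\partial c=(t^{14}-1)/14$ does not lie in $V$, so the tangent vector is non-zero.
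\end{proof}

\begin{proof}[Proof of Theorem \ref{counterexample}]
The group $\Gamma$ of $14$-th roots of unity acts on $\bP^1$ and on $W$ by rescaling $t$. It fixes each $V_c$, and permutes the $p_i$ simply transitively. By Lemma \ref{tangent_family}, $V$ therefore has vanishing sequence $(0,2,4)$ at every $p_i$, and (\ref{normal_map}) is a map of representations of $\Gamma$. If it were surjective, it would be surjective on invariants.

Each cell has codimension $3$, so the invariants of the target have dimension $3$. As $d=27$, each eigenspace $\langle t^k,t^{k+14}\rangle$ of $\Gamma$ on $W$ has dimension $2$, and $V$ is a sum of lines in three different eigenspaces. So the invariants of $T_VG=\Hom(V,W/V)$ also have dimension $3$.

The tangent vector of Lemma \ref{tangent_family} is non-zero and invariant. It is tangent to the cell at $t=1$, and hence to all $14$ cells. The map on invariants thus has a kernel, and is not surjective. Finally, the intersection of the cells has dimension $75-42=33$ by \cite[Theorem 2.3]{eh_cusp}, while its tangent space at $V$ is the kernel of (\ref{normal_map}), which has dimension at least $34$.
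\end{proof}

\begin{rem}
The series $V$ has vanishing sequence $(0,2,13)$ at $0$ and $(0,11,13)$ at $\infty$. It is therefore not fixed by reflection in the unit circle, in agreement with Theorem \ref{real_transversality}.
\end{rem}

\section{Higher genus via cuspidal curves}\label{cuspidal_section}

In this section, we prove Theorem \ref{petri}. We first extend Lemma \ref{relation_gives_kernel} to any genus, and then specialize the resulting kernel to $C_0$, where Proposition \ref{vanishing} applies.

\subsection{Obstructions}
Let $(C,p_1,\ldots,p_n)$ be a smooth pointed curve of genus $g$ over a field of characteristic zero. Let $(L,V)$ be a linear series of degree $d$ on $C$, with vanishing sequence $a^i$ at $p_i$, and let $v_0,\ldots,v_r$ be a basis of $V$. Throughout, $\rho$ is given by (\ref{rho_g}).

\begin{defn}\label{obstruction}
An \textbf{obstruction} for $(L,V)$ is a tensor $\Phi=\sum_\alpha v_\alpha\otimes\eta_\alpha$, where the $\eta_\alpha$ are rational sections of $\omega_C\otimes L^{-1}$, regular away from the $p_i$, such that:
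\begin{enumerate}
\item[(O1)] $\Res_{p_i}v_\beta\eta_\alpha=0$ for all $i,\alpha,\beta$;
\item[(O2)] $\ord_{p_i}\Phi\ge0$ for all $i$;
\item[(O3)] $\sum_\alpha v_\alpha\eta_\alpha=0$.
\end{enumerate}
\end{defn}

When $n=0$, the obstructions are the elements of the kernel of the Petri map.

\begin{lem}\label{unobstructed}
If $(L,V)$ has no non-zero obstruction, then $G^r_d(C,p_\bullet,a^\bullet)$ is smooth of dimension $\rho$ at $(L,V)$.
\end{lem}

\begin{proof}
Conditions (O1)--(O3) are linear, so we may pass to the algebraic closure of the ground field. Lemma \ref{conormal} holds there with the same proof. The space $V$ embeds in each jet space $J_i=L/L(-(d+1)p_i)$. Near $(L,V)$, our scheme is the locus in $G^r_d(C)$ where these subspaces remain in their Schubert cells. It is thus cut out by $\sum_i|a^i|$ equations, and has dimension at least $\rho$. It suffices to show that its tangent space $T$ has dimension $\rho$.

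We compute $T$ as in \cite[Chapter IV, \S 4]{acgh}. Choose a point $q$ different from the $p_i$, and a $g$-dimensional space $\Lambda$ of Laurent tails at $q$ mapping isomorphically to $H^1(C,\cO_C)$. Let $E$ be a multiple of $q$, large enough to bound the poles of the elements of $\Lambda$ and to ensure that $H^1(C,L(E))=0$. A first-order deformation of $L$ is trivial away from $q$, and has transition function $1+\epsilon\lambda$ at $q$, for a unique $\lambda\in\Lambda$. For $v\in V$, the extensions of $v$ to this deformation are the sections $v+\epsilon w$, where $w\in H^0(C,L(E))$ and $w-\lambda v$ is regular at $q$.

Let $N_i$ be the normal space (\ref{normal_space}) of $V\subset J_i$, and consider the map
\begin{equation*}
\delta:\Lambda\oplus\Hom\bigl(V,H^0(C,L(E))\bigr)\to\Hom\bigl(V,L(E)|_E\bigr)\oplus\bigoplus_{i=1}^nN_i.
\end{equation*}
The first component of $\delta(\lambda,\varphi)$ is $v\mapsto\varphi(v)-\lambda v$, and the others are the classes of $\varphi$ in the $N_i$. By the previous paragraph, $T=\ker(\delta)/\End(V)$. If $\delta$ is surjective, then Riemann--Roch gives
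\begin{equation*}
\dim T=g+(r+1)(d+1-g)-\sum_{i=1}^n|a^i|-(r+1)^2=\rho.
\end{equation*}

Suppose instead that a non-zero linear functional vanishes on the image of $\delta$. Put $D=(d+1)(p_1+\cdots+p_n)$ and $P=\omega_C\otimes L^{-1}$. By the residue pairings at $q$ and the $p_i$, the functional has the form $\sum_\alpha v_\alpha\otimes\xi_\alpha$, where the $\xi_\alpha$ are sections of $P(D)/P(-E)$. Its vanishing on the elements $\delta(0,\varphi)$ says that each $\xi_\alpha$ maps to zero in
\begin{equation*}
H^1(C,P(-E))=H^0(C,L(E))^\vee.
\end{equation*}
Hence $\xi_\alpha$ is the image of a global section $\eta_\alpha$ of $P(D)$, and $\Phi=\sum_\alpha v_\alpha\otimes\eta_\alpha$ is non-zero.

The component of the functional at $p_i$ lies in $N_i^\vee$. It is obtained from the expansion of $\Phi$ at $p_i$ by discarding the monomials $x^jy^k$ with $j\ge d+1$ or $k\ge0$, all of which have $j+k\ge0$. So Lemma \ref{conormal} gives (O1) and (O2). By (O2), the differential $\sum_\alpha v_\alpha\eta_\alpha$ is regular everywhere. The functional vanishes on the elements $\delta(\lambda,0)$, so this differential pairs to zero with $H^1(C,\cO_C)$, which gives (O3). Thus $\Phi$ is a non-zero obstruction, contrary to our hypothesis.
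\end{proof}

\subsection{Specialization}

\begin{prop}\label{specialization}
Let $R=\bR[[u]]$ and $K=\bR((u))$. Let $\cC\to\Spec R$ be a flat projective family of curves with sections $p_1,\ldots,p_n$, whose special fiber is the pointed curve $C_0$ of Theorem \ref{petri}, and whose generic fiber is smooth. Then no linear series $(L,V)$ on the generic fiber, defined over $K$, has a non-zero obstruction.
\end{prop}

\begin{proof}
Suppose that $\Phi$ is a non-zero obstruction. Let $\cC^\circ$ and $C_0^\circ$ be the complements of the cusps in $\cC$ and $C_0$. The surface $\cC$ is Gorenstein, and $\cC^\circ$ is smooth over $R$. Hence $\cC$ is normal, and $L$ extends to a line bundle $\cL$ on $\cC^\circ$. The pushforward of $\cL$ to $\cC$ is coherent, so $V\cap H^0(\cC^\circ,\cL)$ is a free $R$-module of rank $r+1$. Take $v_0,\ldots,v_r$ to be a basis of this module. Their restrictions to $C_0^\circ$ are linearly independent, because a section vanishing on $C_0^\circ$ is divisible by $u$.

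Write $\Phi=\sum_\alpha v_\alpha\otimes\eta_\alpha$. After multiplying by a power of $u$, we may assume that none of the $\eta_\alpha$ has a pole along $C_0^\circ$, and that at least one does not vanish along it. Then $\Phi$ restricts to a non-zero real tensor $\Phi_0$ on $C_0^\circ$. Conditions (O1)--(O3) pass to $\Phi_0$. This is clear for (O3). For the other two, use a coordinate along the section $p_i$ and a trivialization of $\cL$ near it; the conditions then assert the vanishing of certain Laurent coefficients, which lie in $R$.

Choose a real coordinate $t$ on the normalization $\bP^1$ of $C_0$, such that $\infty$ is neither a marked point nor the preimage of a cusp. Using a real rational trivialization of $\cL|_{C_0^\circ}$, regard the restrictions of the $v_\alpha$ and $\eta_\alpha/dt$ as elements of $\bR(t)$. We claim that $\Phi_0(s,t)$ is an admissible kernel, with respect to the $n+g$ real points given by the marked points and the cusps. Let $M(t)$ be the matrix of products, as in the proof of Proposition \ref{vanishing}. Neither $M$ nor $\Phi_0(s,t)\Phi_0(t,s)$ depends on the trivialization. Hence $M\,dt$ is regular away from these $n+g$ points, and at the marked points (A1) and (A2) follow from (O1) and (O2).

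It remains to consider the preimage $z$ of a cusp. The products $v_\beta\eta_\alpha$ are sections of the line bundle $\omega_{\cC/R}$ on a punctured neighborhood of the cusp in $\cC$, and they extend over the cusp by normality. Their restrictions are thus local sections of $\omega_{C_0}$, that is, differentials with at most a double pole and no residue at $z$. This gives (A1), and an expansion
\begin{equation*}
M(t)=M_{-2}(t-z)^{-2}+M_0+M_1(t-z)+\cdots.
\end{equation*}
By (\ref{trace_identity}) and (O3), we have $\tr(M(t)^2)=\Phi_0(t,t)^2=0$. Taking the coefficients of $(t-z)^{-4}$, $(t-z)^{-2}$ and $(t-z)^{-1}$, we get
\begin{equation*}
\tr(M_{-2}M_{-2})=\tr(M_{-2}M_0)=\tr(M_{-2}M_1)=0.
\end{equation*}
These are all of the coefficients of negative total degree in $\tr(M(s)M(t))$. So (A2) holds at $z$, by (\ref{trace_identity}). The claim is proved, and it contradicts Proposition \ref{vanishing}.
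\end{proof}

\begin{proof}[Proof of Theorem \ref{petri}]
Consider a flat projective family of $n$-pointed curves over a real variety $S$, with fiber $C_0$ over $0\in S(\bR)$. We may assume that $S$ is affine and that the fibers are geometrically integral. For fixed $d$, there are finitely many choices of $r$ and $a^1,\ldots,a^n$, so we may treat one at a time. Let $Z\to S$ parametrize the linear series on smooth fibers which have vanishing sequences exactly $a^i$, and at which the tangent space of $G^r_d(C,p_\bullet,a^\bullet)$ has dimension greater than $\rho$. This is a scheme of finite type over $\bR$. We must show that $0$ is not in the closure of the image of $Z(\bR)$.

Suppose that it is. Then, for every $\epsilon>0$, some real point of $Z$ maps to within distance $\epsilon$ of $0$. By the Tarski--Seidenberg principle \cite[\S 5.2]{bcr}, the same holds over the real closed field of real Puiseux series, where we may take $\epsilon$ to be infinitesimal. The resulting point of $Z$ has finitely many coordinates, so after renaming the variable it is defined over $K=\bR((u))$. Its image in $S$ extends to a map $\Spec\bR[[u]]\to S$ sending the closed point to $0$.

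Pulling back, we obtain a family as in Proposition \ref{specialization}. Its generic fiber has the rational point $p_1$, so our point of $Z(K)$ is represented by a linear series $(L,V)$ defined over $K$. By Lemma \ref{unobstructed}, this series has a non-zero obstruction, which contradicts Proposition \ref{specialization}.

For the last assertion, take a real algebraic versal deformation of the pointed curve $C_0$. As $C_0$ is reduced with planar singularities, $S$ is smooth at $0$ and the general fiber is smooth. Every neighborhood of $0$ in $S(\bR)$ therefore contains a non-empty open set of smooth fibers. By openness of versality, these fill an open subset of $\cM_{g,n}(\bR)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{acgh} E. Arbarello, M. Cornalba, P. Griffiths, and J. Harris, \textit{Geometry of algebraic curves, Vol. I}, Grundlehren Math. Wiss. \textbf{267}, Springer, 1985.

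\bibitem{bcr} J. Bochnak, M. Coste, and M.-F. Roy, \textit{Real algebraic geometry}, Ergeb. Math. Grenzgeb. (3) \textbf{36}, Springer, 1998.

\bibitem{cop} M. Chan, B. Osserman, and N. Pflueger, \textit{The Gieseker--Petri theorem and imposed ramification}, Bull. Lond. Math. Soc. \textbf{51} (2019), 945--960. arXiv:1804.00178.

\bibitem{eh_cusp} D. Eisenbud and J. Harris, \textit{Divisors on general curves and cuspidal rational curves}, Invent. Math. \textbf{74} (1983), 371--418.

\bibitem{eh_lls} D. Eisenbud and J. Harris, \textit{Limit linear series: basic theory}, Invent. Math. \textbf{85} (1986), 337--371.

\bibitem{eg} A. Eremenko and A. Gabrielov, \textit{Rational functions with real critical points and the B. and M. Shapiro conjecture in real enumerative geometry}, Ann. of Math. (2) \textbf{155} (2002), 105--129.

\bibitem{gwpl} C. G. Gibson, K. Wirthm\"uller, A. A. du Plessis, and E. Looijenga, \textit{Topological stability of smooth mappings}, Lecture Notes in Math. \textbf{552}, Springer, 1976.

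\bibitem{gieseker} D. Gieseker, \textit{Stable curves and special divisors: Petri's conjecture}, Invent. Math. \textbf{66} (1982), 251--275.

\bibitem{gl} M. Gillespie and J. Levinson, \textit{Monodromy and K-theory of Schubert curves via generalized jeu de taquin}, J. Algebraic Combin. \textbf{45} (2017), 191--243. arXiv:1602.02375.

\bibitem{kp} S. N. Karp and K. Purbhoo, \textit{Universal Pl\"ucker coordinates for the Wronski problem and positivity in real Schubert calculus}, arXiv:2309.04645.

\bibitem{kwy} A. Knutson, A. Woo, and A. Yong, \textit{Singularities of Richardson varieties}, Math. Res. Lett. \textbf{20} (2013), 391--400.

\bibitem{lw} V. Lakshmibai and J. Weyman, \textit{Multiplicities of points on a Schubert variety in a minuscule $G/P$}, Adv. Math. \textbf{84} (1990), 179--208.

\bibitem{levinson} J. Levinson, \textit{One-dimensional Schubert problems with respect to osculating flags}, Canad. J. Math. \textbf{69} (2017), 143--185. arXiv:1504.06542.

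\bibitem{lp} J. Levinson and K. Purbhoo, \textit{A topological proof of the Shapiro--Shapiro conjecture}, Invent. Math. \textbf{226} (2021), 521--578.

\bibitem{mtv1} E. Mukhin, V. Tarasov, and A. Varchenko, \textit{The B. and M. Shapiro conjecture in real algebraic geometry and the Bethe ansatz}, Ann. of Math. (2) \textbf{170} (2009), 863--881.

\bibitem{mtv2} E. Mukhin, V. Tarasov, and A. Varchenko, \textit{Schubert calculus and representations of the general linear group}, J. Amer. Math. Soc. \textbf{22} (2009), 909--940.

\bibitem{mv} E. Mukhin and A. Varchenko, \textit{Multiple orthogonal polynomials and a counterexample to the Gaudin Bethe ansatz conjecture}, Trans. Amer. Math. Soc. \textbf{359} (2007), 5383--5418.

\bibitem{purbhoo} K. Purbhoo, \textit{Wronskians, cyclic group actions, and ribbon tableaux}, Trans. Amer. Math. Soc. \textbf{365} (2013), 1977--2030.

\bibitem{rr} S. Ramanan and A. Ramanathan, \textit{Projective normality of flag varieties and Schubert varieties}, Invent. Math. \textbf{79} (1985), 217--224.

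\bibitem{sottile} F. Sottile, \textit{The special Schubert calculus is real}, Electron. Res. Announc. Amer. Math. Soc. \textbf{5} (1999), 35--39.

\bibitem{speyer} D. E. Speyer, \textit{Schubert problems with respect to osculating flags of stable rational curves}, Algebr. Geom. \textbf{1} (2014), 14--45. arXiv:1209.5409.

\end{thebibliography}

\end{document}
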